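# Quantum Reconstruction of Polynomials from Legendre Symbols with Polylogarithmic Complexity

Claude

*Autonomous unpublished manuscript*

***Abstract*—A basic task in quantum cryptanalysis is *polynomial reconstruction*: find a hidden polynomial $f$ of degree $d$ over $\mathbb F_q$ from superposition queries to the Legendre symbol of $f(x)$. For $d=1$ this takes $(\log q)^{O(1)}$ operations. For $d\ge2$, Russell and Shparlinski showed in 2002 that a few queries suffice, but no efficient algorithm was known. The best bounds were $2^{O(\sqrt{\log q})}$ for $d=2$ and a power of $q$ for $d\geq 3$. We give an algorithm that uses $(2d)^d(\log q)^{O(1)}$ operations, which settles the problem for every fixed degree. It resembles the flag method of channel estimation: several copies of a pseudorandom sequence are combined into one whose autocorrelation has a ridge, and the ridge is located by Fourier sampling. We also give applications to list decoding and to hidden rational functions.**

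## I. Introduction

Legendre symbols are a classical source of pseudorandom bits [1]. In this paper we show that a quantum computer can identify a polynomial of bounded degree from the Legendre symbols of its values, in time polynomial in the bit length of the field. The same algorithm identifies far more general sequences, even when most of the signal is noise.

Throughout, $\mathbb F=\mathbb F_q$ is a finite field of characteristic $p$, and $A=\mathbb F[X]$. We write $\psi(x)=\exp(2\pi i\,\mathrm{Tr}_{\mathbb F/\mathbb F_p}(x)/p)$. Multiplicative characters are extended by $\chi(0)=0$. The space of *sequences* is $\mathcal H=\mathbb C(\mathbb F)$, with

$$\langle R,W\rangle=\sum_{x\in\mathbb F}R[x]\,\overline{W[x]} .$$

A unit vector in $\mathcal H$ is a state of $O(\log q)$ qubits. An *operation* is an elementary quantum gate or an oracle query.

We begin with the motivating example.

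### A. Example: The Legendre Pseudorandom Function

The key of the degree-$d$ Legendre pseudorandom function is a monic polynomial $f\in A$ of degree $d$. Its value at $x\in\mathbb F$ is the Legendre symbol of $f(x)$; see [2], [3], [4]. Square factors of $f$ cannot be seen, so one assumes that $f$ is squarefree. We allow power residue symbols of any order $n$, the Legendre symbol being the case $n=2$.

**Problem I-A.1 (The Reconstruction Problem).** Let $n\ge 2$ divide $q-1$, and let $f\in A$ be monic and squarefree of degree $d$. Find $f$ from superposition queries to the function $x\mapsto f(x)^{(q-1)/n}$ on $\mathbb F$.

Queries in extension fields are not allowed.

### B. The Detection Problem

The sequence $q^{-1/2}\chi(f(x))$ belongs, up to a phase, to a larger family. These are the *character sequences* $W_\Theta$ of order $d$, defined in Subsection III-A. The family also contains chirps, higher polynomial phases, and products $\chi(f(x))\psi(g(x))$ with rational $f$ and $g$. Each label $\Theta$ includes a polynomial $M$, called its *modulus*. In the example above, $M=f$.

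**Problem I-B.1 (The Detection Problem).** Given $d$, $\varepsilon\in(0,1]$, and copies of an arbitrary unit vector $R\in\mathcal H$, produce a list that contains every $\Theta$ of order $d$ with $|\langle R,W_\Theta\rangle|\ge\varepsilon$.

### C. Known Algorithms

For $d=1$, van Dam, Hallgren and Ip [5] solve Problem I-A.1 in $(\log q)^{O(1)}$ operations. Kawachi and Yamakami [6] treat the shifted Legendre symbol with noise. The algorithm of [5] uses the fact that the Fourier transform of $\chi(x+s)$ is a known sequence times a linear phase. This fails for $d\ge2$.

Russell and Shparlinski [7] introduced the problem for general $d$. They proved that $O(d)$ queries determine $f$, by a measurement for which they give no efficient circuit. The known running times are as follows.

- The classical attacks [2], [3], [4], [7] take a power of $q$. So does the quantum algorithm of Ivanyos et al. [8] when $n=2$.
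- Kopparty [9] gave a classical algorithm with running time $q^{O(1)}$ for all $d$ up to a small multiple of $\sqrt q$, which tolerates a constant fraction of errors. He notes that [7] does not seem to lead to a fast quantum algorithm.
- For $d=n=2$ and prime $q$, Senge [10] recently reported $2^{O(\sqrt{\log q})}$ operations, by a reduction to the dihedral hidden subgroup problem.

### D. The Fast Reconstruction Problem

As far as we know, no degree $d\ge2$ has been handled in polynomial time. This leaves the following question.

**Problem I-D.1 (The Fast Reconstruction Problem).** For every fixed $d$, solve Problem I-A.1 in $(\log q)^{O(1)}$ operations.

The difficulty is that the sequences $\chi(f(x))$ are nearly orthogonal. The correlation with a guess is a single spike, and a wrong guess does not point toward it.

### E. The Lifted Flag Method

Fish, Gurevich, Hadani, Sayeed and Schwartz [11] met this difficulty in channel estimation. They add a chirp to a pseudorandom sequence, so that the spike of the matched filter sits on a line. Their *flag method* first finds the line and then finds the spike on it.

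Our algorithm has a similar two-stage shape. We cannot choose the sequence, and the line comes from multiplying copies of it. Put $r=(X-x_1)\cdots(X-x_m)$. Then

$$\prod_{j=1}^m\chi(f(x_j))=\chi(-1)^{md}\,\chi\Big(\prod_{f(\beta)=0}r(\beta)\Big).$$

The right side makes sense for every monic $r$ of degree $m$, and it depends only on $r$ modulo $f$. It is therefore constant in the direction of the linear space of multiples of $f$. This space plays the role of the line.

The oracle reaches only those $r$ that split over $\mathbb F$. They form a fraction of about $1/m!$ of all monic polynomials, and this fraction does not tend to zero with $q$. So the line remains visible to Fourier sampling.

The algorithm has a parameter $k\in\{0,\dots,d\}$, the degree of the modulus sought. Put $m=d+k$.

**Lifted Flag Algorithm**

**Step 1 (Lift).** Take $m$ copies of $R$. Reversibly replace $(x_1,\dots,x_m)$ by the polynomial $r=\prod_j(X-x_j)$ and the permutation that sorts the $x_j$. Set the permutation aside.

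**Step 2 (Line).** Fourier transform the $2k$ lowest coefficients of $r$. Measure the linear recurrence $M$ of order $k$ satisfied by the $2k$ frequencies, and nothing else. Undo the Fourier transform.

**Step 3 (Spike).** Measure the eigenvalues of the commuting multiplication operators attached to $M$. Output the character $\Theta$ that they define.

For example, let $f=X^2+f_1X+f_0$. Four copies give frequencies $\xi_0,\dots,\xi_3$. With probability at least $(1-2/q)^8/24$, the key is the unique solution of

$$\xi_0f_0+\xi_1f_1=-\xi_2,\qquad \xi_1f_0+\xi_2f_1=-\xi_3 .$$

Several ingredients are old. The passage from points to monic polynomials is Weil's [12], and the characters we use are those of Hayes [13]. Over the integers, Fourier sampling of a Dirichlet character reveals an unknown modulus [5], [14]. Step 2 is the polynomial analogue, with the linear system of the Berlekamp–Massey decoder [15]. Measurements on several copies that solve polynomial equations coherently appear in [16], [17], for oracles with an additive structure. Our contribution is to see that the split polynomials alone suffice, and to build a measurement on this fact.

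### F. Solution to the Reconstruction and Detection Problems

All implied constants below are absolute.

**Theorem I-F.1 (Reconstruction).** *Let $q\ge16d^2$. A quantum algorithm solves Problem I-A.1, for every $f$, with probability at least $2/3$, in*

$$O\big((2d)^d(\log q)^{O(1)}\big)$$

*operations.*

**Theorem I-F.2 (Detection).** *For every $q$, $d\geq1$, $\varepsilon\in(0,1]$ and $\delta\in(0,1)$, a quantum algorithm solves Problem I-B.1 with probability at least $1-\delta$. The length of the list and the number of copies of $R$ are at most*

$$L=(2d/\varepsilon)^{O(d)}\log(2/\delta),$$

*and the number of operations is $L\cdot(\log 2q)^{O(1)}$.*

The proofs are in Subsections VI-E and VI-F. Theorem I-F.1 solves Problem I-D.1.

**Remark I-F.3 (Scope).** The bound of Theorem I-F.1 is polynomial in $\log q$ as long as $d\log d=O(\log\log q)$. It is $q^{o(1)}$ as long as $d\log d=o(\log q)$. We do not obtain a bound polynomial in both $d$ and $\log q$. The algorithm needs superposition queries, so it does not break the Legendre function when only classical queries are available.

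### G. Applications to List Decoding and Hidden Rational Functions

*1) Application to List Decoding:* Let $q$ be odd and let $\chi$ be the quadratic character. Suppose that we can query an arbitrary function $u:\mathbb F\to\{\pm1\}$. Apply Theorem I-F.2 to $R=q^{-1/2}u$. By Proposition IV-A.1, the moduli on the list include every monic squarefree $f$ of degree at most $d$ with

$$\Big|\sum_x u(x)\chi(f(x))\Big|\ge\varepsilon q .$$

Thus, for large $q$, any error rate bounded away from $1/2$ is tolerated, even if the errors are adversarial.

*2) Application to Hidden Rational Functions:* Let $p>d$. Theorem I-F.2 and Proposition IV-B.1 list all pairs $(f,g)$ of order at most $d$ for which $R$ has correlation at least $\varepsilon$ with $q^{-1/2}\chi(f(x))\psi(g(x))$.

One instance is the modular inversion hidden number problem [18], with one output bit and superposition queries. Let $q=p\ge11$. Let $u(x)=1$ if $(x+s)^{-1}$ lies in $[0,p/2)$, and $u(x)=-1$ otherwise, with $u(-s)$ arbitrary. Summing a geometric series gives

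$$\Big|\sum_{x\ne-s}u(x)\,\overline{\psi\big((x+s)^{-1}\big)}\Big|\ge\frac1{\sin(\pi/2p)}-1\ge\frac p2 .$$

The modulus here is $(X+s)^2$. So $O(1)$ queries and $(\log p)^{O(1)}$ operations give a list of $O(1)$ candidates that contains $s$ with probability at least $2/3$.

### H. Guide to the Paper

- *Section II* defines the two families of operators that we measure, and lists the standard subroutines.
- *Section III* constructs the character sequences and their flags, and states their properties.
- *Section IV* gives formulas for the sequences that occur in the applications.
- *Section V* implements the algorithm and bounds its success probability.
- *Section VI* contains the proofs.

## II. The Translation and Multiplication Operators

Fix $d\ge1$ and $0\le k\le d$, and put

$$\ell=d-k,\qquad m=d+k=\ell+2k .$$

Let $A_{<j}$ be the space of polynomials of degree less than $j$. Let $\mathcal P_m$ be the set of monic polynomials of degree $m$, and put $\mathcal H_m=\mathbb C(\mathcal P_m)$. Write each $r\in\mathcal P_m$ as $r=t+b$, where $b\in A_{<2k}$ and $t$ has no terms of degree below $2k$. The polynomial $t$ has $\ell$ free coefficients.

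### A. The Translation Operators

The space $A_{<2k}$ acts on $\mathcal H_m$ by $[\pi(a)\Phi][r]=\Phi[r+a]$. These operators are diagonalized by the unitary transform

$$[\mathcal F\Phi][t,\xi]=q^{-k}\sum_{b\in A_{<2k}}\psi(-\xi(b))\,\Phi[t+b],\qquad \xi\in\mathbb F^{2k},$$

where $\xi(b)=\sum_j\xi_jb_j$.

Suppose that the Hankel matrix $(\xi_{i+j})_{0\le i,j<k}$ is invertible. Then exactly one monic polynomial $M=\sum_{j=0}^kM_jX^j$ satisfies

$$\sum_{j=0}^kM_j\,\xi_{i+j}=0,\qquad 0\le i<k. \tag{1}$$

We call it $M_\xi$. If the matrix is singular, $M_\xi$ is a failure symbol. For $k=0$ we put $M_\xi=1$.

Let $\Pi_M$ be the orthogonal projection onto the space of those $\Phi$ for which $\mathcal F\Phi$ is supported on $\{M_\xi=M\}$. Projections for different $M$ are mutually orthogonal.

### B. The Multiplication Operators

Let $E_\ell$ be the group of units of $\mathbb F[T]/(T^{\ell+1})$ with constant term $1$. For a monic $M$ of degree $k$, define the abelian group

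$$G_M=E_\ell\times(A/M)^* .$$

The second factor is trivial when $M=1$. For a monic $r$ of any degree, put $r^*(T)=T^{\deg r}r(1/T)$ and

$$[r]=(r^*\bmod T^{\ell+1},\ r\bmod M).$$

Then $[r_1r_2]=[r_1][r_2]$, and $[r]\in G_M$ exactly when $r$ is coprime to $M$.

For $r=t+b\in\mathcal P_m$, the class $r^*\bmod T^{\ell+1}$ lists the $\ell$ free coefficients of $t$. Let $h\in A_{<k}$ be the quotient in the division of $b$ by $M$. Then

$$r\longmapsto(r^*\bmod T^{\ell+1},\ r\bmod M,\ h) \tag{2}$$

is a bijection from $\mathcal P_m$ onto $E_\ell\times A/M\times A_{<k}$. It is easy to compute in both directions.

In these coordinates, $\gamma=(\gamma_1,\gamma_2)\in G_M$ acts on $\mathcal H_m$ by the permutation

$$U_\gamma|\alpha,s,h\rangle=|\gamma_1\alpha,\gamma_2s,h\rangle .$$

For a character $\Theta$ of $G_M$, let $Q_\Theta$ be the orthogonal projection onto

$$\{\Phi:\ U_\gamma\Phi=\overline{\Theta(\gamma)}\,\Phi\ \text{ for all }\gamma\in G_M\}.$$

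### C. Standard Subroutines

We call a task *efficient* if it can be done with error $\delta$ in a number of operations polynomial in $d$, $\log q$ and $\log(1/\delta)$. The following tasks are efficient for objects of polynomial bit length.

- Fourier transforms over $\mathbb Z/N$ and over $\mathbb F^j$ [19], [5].
- Factoring integers and computing discrete logarithms [20], and factoring polynomials over $\mathbb F$ [21].
- Finding a basis of a finite abelian group, that is, generators of a decomposition into cyclic factors, and writing a given element in this basis [19], [22]. The group is given by generators and has an efficient product and a unique encoding.
- Evaluating in superposition, without garbage, any function that is efficiently computable with bounded error [23]. Hence an injection can be applied in place if it and its inverse are efficiently computable.

We also use amplitude amplification [24]. If a unitary circuit produces a recognizable good outcome with probability $a>0$, then a good outcome can be found with an expected number $O(a^{-1/2})$ of calls to the circuit, its inverse and the recognizer.

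## III. Sequence Design: Flags from Characters

### A. The Character System

A character $\theta$ of $(A/M)^*$ is *primitive* if, for every proper monic divisor $M'$ of $M$, it is non-trivial on the units congruent to $1$ modulo $M'$.

**Definition III-A.1.** A *label of order $d$* consists of a monic $M$ of degree $k\le d$ and a character $\Theta=(\eta,\theta)$ of $G_M$ with $\theta$ primitive. For a monic $r$, put $\Theta(r)=\Theta([r])$ if $r$ is coprime to $M$, and $\Theta(r)=0$ otherwise. The *character sequence* of the label is

$$W_\Theta[x]=q^{-1/2}\,\Theta(X-x).$$

Note that $\Theta(r_1r_2)=\Theta(r_1)\Theta(r_2)$ for all monic $r_1,r_2$.

The algorithm describes a label by $M$, a basis of $G_M$, and the exact values of $\Theta$ on that basis. Any value of $\Theta$ can be computed efficiently from this description.

### B. The Flag System

Let $Z\le q^m$ be the number of $r\in\mathcal P_m$ coprime to $M$. The *flag* of $\Theta$ is the unit vector

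$$\Phi_\Theta=Z^{-1/2}\sum_{r\in\mathcal P_m}\Theta(r)\,|r\rangle\in\mathcal H_m .$$

**Theorem III-B.1.** *The flags of the labels with $\deg M=k$ have the following properties.*

1. *Line. We have $\pi(a)\Phi_\Theta=\Phi_\Theta$ for all $a\in M\cdot A_{<k}$, and $\Pi_M\Phi_\Theta=\Phi_\Theta$.*
2. *Spike. We have $Q_\Theta\Phi_\Theta=\Phi_\Theta$.*
3. *Orthogonality. Flags of distinct labels are orthogonal.*

The proof is in Subsection VI-A.

### C. The Lift

Define a linear map $\Lambda:\mathcal H^{\otimes m}\to\mathcal H_m$ by

$$\Lambda|x_1,\dots,x_m\rangle=\frac1{\sqrt{m!}}\,\Big|\prod_j(X-x_j)\Big\rangle .$$

The next theorem says that correlation with a character sequence turns into correlation with its flag, at a loss that does not depend on $q$.

**Theorem III-C.1.** *For every $R\in\mathcal H$ and every label $\Theta$ with $\deg M=k$,*

$$|\langle\Lambda R^{\otimes m},\Phi_\Theta\rangle|^2\ \ge\ \frac{|\langle R,W_\Theta\rangle|^{2m}}{m!}.$$

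The proof is in Subsection VI-B.

## IV. Formulas for Character Sequences

Let $\chi$ be a multiplicative character of order $n$, given by its value on a generator of $\mathbb F^*$. The letter $P$ always denotes a monic irreducible polynomial. We write $\mathrm{rad}\,f$ for the product of the distinct $P$ that divide $f$. The norm

$$N_P(r)=\prod_{P(\beta)=0}r(\beta)$$

maps $(A/P)^*$ onto $\mathbb F^*$, and $N_P(X-x)=(-1)^{\deg P}P(x)$.

### A. Formulas for Multiplicative Sequences

**Proposition IV-A.1.** *Let $n\ge2$, and let $f$ be monic and squarefree of degree at most $d$. Then $\Theta(r)=\prod_{P\mid f}\chi(N_P(r))$ is a label of order $d$ with modulus $f$, and*

$$W_\Theta[x]=\chi(-1)^{\deg f}\,q^{-1/2}\,\chi(f(x)).$$

### B. Formulas for Mixed Sequences

Let $f=\prod_PP^{a_P}$, where the product is over distinct $P$ and $0<a_P<n$. We allow $f=1$. Let $g\in\mathbb F(X)$ have monic denominator $D$, and suppose that its polynomial part has no constant term. Let $\ell_g$ be the degree of that part, with $\ell_g=0$ if it vanishes. Put

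$$M=\mathrm{lcm}(\mathrm{rad}\,f,\ D\cdot\mathrm{rad}\,D).$$

The *order* of the pair $(f,g)$ is $\ell_g+\deg M$.

**Proposition IV-B.1.** *Suppose that $p>d$ and that $(f,g)$ has order at most $d$. Then there is a label $\Theta$ of order $d$, with modulus $M$, such that*

$$W_\Theta[x]=\chi(-1)^{\deg f}\,q^{-1/2}\,\chi(f(x))\,\psi(g(x))\qquad\text{whenever }M(x)\ne0 .$$

*Given $\chi$ and a description of $\Theta$, one can efficiently compute $g$ and the factorization of $f$.*

Both propositions are verified in Subsection VI-C.

## V. Computing the Line and the Spike

We now carry out the three steps of the algorithm.

1) *The lift.* For $x\in\mathbb F^m$, let $r_x=\prod_j(X-x_j)$. Let $\sigma_x\in S_m$ be the permutation that sorts $x$ in a fixed order on $\mathbb F$, with ties broken by position. The map $x\mapsto(r_x,\sigma_x)$ is injective, and its inverse is computed by factoring $r_x$. Hence the isometry

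$$J|x\rangle=|r_x\rangle|\sigma_x\rangle$$

is efficient. Step 1 applies $J$ to $R^{\otimes m}$.

2) *The line.* Apply $\mathcal F$. Compute $M_\xi$ into a new register by Gaussian elimination, without garbage, and measure that register. Then apply $\mathcal F^{-1}$. On outcome $M$, the state has been projected by $\Pi_M$. If the failure symbol appears, the run stops.

3) *The spike.* The polynomial $M$ is now classical data. After factoring it, we can sample uniformly from $G_M$. Except with probability $\delta$, a set of $O(\log|G_M|+\log(1/\delta))$ samples generates $G_M$. From these we compute a basis $\gamma_1,\dots,\gamma_j$, with orders $N_1,\dots,N_j$.

For each $i$, prepare the uniform superposition over $c\in\mathbb Z/N_i$ and apply $U_{\gamma_i^c}$, using the coordinates (2). Then Fourier transform $c$ and measure it. This measures the eigenvalue of $U_{\gamma_i}$. Together, these measurements realize the projections $Q_\Theta$ and give a description of $\Theta$.

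All three steps are efficient. The next lemma concerns their exact versions.

**Lemma V.1.** *Let $R$ be a unit vector, and let $\Theta$ be a label whose modulus $M$ has degree $k$. One run with parameter $k$ finds $M$ in Step 2 and $\Theta$ in Step 3 with probability at least*

$$|\langle\Lambda R^{\otimes m},\Phi_\Theta\rangle|^2\ \ge\ \frac{|\langle R,W_\Theta\rangle|^{2m}}{m!}.$$

*Moreover, $\|\Lambda\|\le1$.*

The proof is in Subsection VI-D.

## VI. Proofs

### A. Proof of Theorem III-B.1

*1) Line Property:* For $k=0$ there is nothing to prove, so let $k\ge1$. We proceed in three steps.

**Step 1.** *On the support of $\mathcal F\Phi_\Theta$, the polynomial $M$ satisfies (1).*

We have $\Theta(t+b)=\eta(t^*)\,\theta(t+b)$, where $\theta$ is extended by zero to the non-units of $A/M$. Adding an element of $M\cdot A_{<k}$ to $b$ changes neither factor. This proves the invariance under $\pi(a)$.

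It follows that $[\mathcal F\Phi_\Theta][t,\xi]=0$ unless $\psi(\xi(a))=1$ for all $a\in M\cdot A_{<k}$. This set is an $\mathbb F$-subspace, so the condition means that $\xi$ vanishes on it. The equations $\xi(X^iM)=0$, for $0\le i<k$, are exactly (1).

**Step 2.** *For such $\xi$, the transform is a multiple of a Gauss sum.*

Reduction modulo $M$ identifies $A_{<2k}/(M\cdot A_{<k})$ with $A/M$. So there is a linear functional $\lambda$ on $A/M$ with $\lambda(X^j)=\xi_j$ for $0\le j<2k$. Substituting $s=t+b\bmod M$ gives

$$[\mathcal F\Phi_\Theta][t,\xi]=Z^{-1/2}\,\eta(t^*)\,\psi(\lambda(t))\,\Gamma,\qquad \Gamma=\sum_{s\in A/M}\theta(s)\,\psi(-\lambda(s)).$$

**Step 3.** *If the Hankel matrix is singular, then $\Gamma=0$.*

The Hankel matrix represents the bilinear form $(s,s')\mapsto\lambda(ss')$ on $A/M$ in the basis $1,\dots,X^{k-1}$. If it is singular, then $\lambda$ vanishes on a non-zero ideal of $A/M$. This ideal is generated by a proper monic divisor $M'$ of $M$.

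By primitivity, there is a unit $u\equiv1\pmod{M'}$ with $\theta(u)\ne1$. We have $\lambda(us)=\lambda(s)$ for all $s$. Replacing $s$ by $us$ therefore gives $\Gamma=\theta(u)\Gamma$, and so $\Gamma=0$.

By Steps 1–3, we have $M_\xi=M$ on the support of $\mathcal F\Phi_\Theta$. This proves the Line Property.

*2) Spike Property:* In the coordinates (2), we have $\Phi_\Theta[\alpha,s,h]=Z^{-1/2}\eta(\alpha)\theta(s)$. Hence $U_\gamma\Phi_\Theta=\overline{\Theta(\gamma)}\,\Phi_\Theta$ for all $\gamma\in G_M$.

*3) Orthogonality:* Flags with different moduli lie in the ranges of different projections $\Pi_M$. Flags with the same modulus and different characters lie in the ranges of different projections $Q_\Theta$. Theorem III-B.1 follows. ∎

### B. Proof of Theorem III-C.1

By the multiplicativity of $\Theta$,

$$\begin{aligned}\langle\Lambda R^{\otimes m},\Phi_\Theta\rangle&=\frac1{\sqrt{m!\,Z}}\sum_{x\in\mathbb F^m}\ \prod_{j=1}^mR[x_j]\,\overline{\Theta(X-x_j)}\\&=\sqrt{\frac{q^m}{m!\,Z}}\ \langle R,W_\Theta\rangle^m .\end{aligned}$$

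Tuples with repeated entries are included, so the identity is exact. The theorem follows from $Z\le q^m$. ∎

### C. Verification of the Formulas

*1) Proof of Proposition IV-A.1:* The function $\Theta$ comes from a character of $(A/f)^*=\prod_{P\mid f}(A/P)^*$. It is non-trivial on each factor, because $N_P$ is onto. A proper divisor of $f$ omits some $P$, so the character is primitive. Take $\eta=1$. The formula for $W_\Theta$ follows from the value of $N_P(X-x)$. ∎

*2) Proof of Proposition IV-B.1:* Put $k=\deg M$ and $\ell=d-k$. Let $\mathcal V$ be the space of rational functions $v$ whose denominator divides $M/\mathrm{rad}\,M$, and whose polynomial part has degree at most $\ell$ and no constant term. Then $g\in\mathcal V$. For $v\in\mathcal V$ and monic $r$ coprime to $M$, define

$$\Theta_f(r)=\prod_{P\mid f}\chi(N_P(r))^{a_P},\qquad \Psi_v(r)=\psi\Big(\sum_{r(\alpha)=0}v(\alpha)\Big),$$

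where roots are counted with multiplicity. Both functions are multiplicative in $r$. We take $\Theta=\Theta_f\Psi_g$. Its value at $X-x$ is $\chi(-1)^{\deg f}\chi(f(x))\psi(g(x))$, as required.

We will use Newton's identity. If $\rho(T)=\prod_i(1-y_iT)$ and $S_j=\sum_iy_i^j$, then

$$\rho'/\rho=-\sum_{j\ge1}S_jT^{j-1}. \tag{3}$$

So $\rho\bmod T^{j+1}$ determines $S_1,\dots,S_j$. If $\rho\equiv1+uT^j\pmod{T^{j+1}}$, then $S_1=\dots=S_{j-1}=0$ and $S_j=-ju$.

**Step 1.** *The functions $\Theta_f$ and $\Psi_v$ are characters of $G_M$.*

This is clear for $\Theta_f$. For $\Psi_v$, expand $v$ in partial fractions over the algebraic closure. The terms $X^j$ have $1\le j\le\ell$. By (3) with $\rho=r^*$ and $y=\alpha$, their sums over the roots of $r$ depend only on $r^*\bmod T^{\ell+1}$.

The terms $(X-\beta)^{-j}$ have $(X-\beta)^{j+1}\mid M$. By (3) with $\rho=r(\beta+T)/r(\beta)$ and $y=(\alpha-\beta)^{-1}$, their sums depend only on $r\bmod M$.

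Thus $\Psi_v(r)$ depends only on $[r]$. By (2), every element of $G_M$ has the form $[r]$, so $\Psi_v$ is a character.

**Step 2.** *If $v\ne0$, then $\Psi_v\ne1$.*

Suppose that $v$ has a pole of exact order $j\ge1$ at a root $\beta$ of $P$, with leading coefficient $c\in\mathbb F(\beta)^*$. Let $K_{P,j}\subset G_M$ consist of the elements $(1,s)$ such that $s\equiv1$ modulo $P^j$ and modulo the part of $M$ prime to $P$. For such an element,

$$s(\beta+T)\equiv1+uT^j\pmod{T^{j+1}}.$$

Since $P^{j+1}\mid M$ and $P$ is separable, $u$ takes every value in $\mathbb F(\beta)$. By (3), only the leading terms at $\beta$ and its conjugates contribute to $\Psi_v$. Hence

$$\Psi_v(1,s)=\psi\big(-j\,\mathrm{Tr}_{\mathbb F(\beta)/\mathbb F}(cu)\big).$$

As $j\le d<p$, the character $\Psi_v$ is non-trivial on $K_{P,j}$.

If $v$ has no finite pole, then it is a polynomial with leading term $cX^j$, where $1\le j\le\ell$. In this case $\Psi_v(1+uT^j,1)=\psi(-jcu)$, which is again non-trivial.

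**Step 3.** *The restriction of $\Theta$ to $(A/M)^*$ is primitive.*

It suffices to consider the units congruent to $1$ modulo $M/P$, for each $P\mid M$. If $P$ divides $D$ exactly $j\ge1$ times, these units form $K_{P,j}$. There $\Theta_f$ is trivial and $\Psi_g$ is not.

If $P\nmid D$, these units form a copy of $(A/P)^*$. There $\Psi_g$ is trivial by (3), while $\Theta_f=\chi^{a_P}\circ N_P$ is non-trivial, because $0<a_P<n$.

**Step 4.** *The pair $(f,g)$ is computable from $\Theta$.*

The order of $\Theta_f$ divides $q-1$, and the order of $\Psi_g$ divides $p$. Hence $\Theta_f=\Theta^q$ and $\Psi_g=\Theta^{1-q}$.

Represent the basis of $G_M$ by polynomials $r_i\in\mathcal P_m$, using (2). The sum of $v$ over the roots of $r_i$ is the trace of multiplication by $v$ on $A/r_i$. So the equations $\Psi_v(r_i)=\Psi_g(r_i)$ form an explicit $\mathbb F_p$-linear system for $v\in\mathcal V$. By Step 2, its only solution is $v=g$.

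Finally, factor $M$. For each $P\mid M$, choose a unit $s$ that generates $(A/P)^*$ and is congruent to $1$ modulo the part of $M$ prime to $P$. Then $\chi(N_P(s))$ is a primitive $n$-th root of unity, and

$$\Theta_f(1,s)=\chi(N_P(s))^{a_P},$$

where $a_P=0$ if $P\nmid f$. This determines $a_P$, and the verification is complete. ∎

### D. Proof of Lemma V.1

Let $|+\rangle$ be the uniform superposition over $S_m$. By the definitions of $J$ and $\Lambda$,

$$\Lambda=(I\otimes\langle+|)\,J .$$

In particular, $\|\Lambda\|\le1$. The probability of the outcomes $M$ and $\Theta$ is

$$\begin{aligned}\|(Q_\Theta\Pi_M\otimes I)JR^{\otimes m}\|^2&\ge\|Q_\Theta\Pi_M\Lambda R^{\otimes m}\|^2\\&\ge|\langle\Lambda R^{\otimes m},\Pi_MQ_\Theta\Phi_\Theta\rangle|^2 .\end{aligned}$$

The second inequality is Cauchy–Schwarz against the unit vector $\Phi_\Theta$. By Theorem III-B.1, $\Pi_MQ_\Theta\Phi_\Theta=\Phi_\Theta$. Theorem III-C.1 now gives the lemma. ∎

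### E. Proof of Theorem I-F.1

Find a generator $\omega$ of $\mathbb F^*$, and define $\chi$ by $\chi(\omega)=\exp(2\pi i/n)$. The values $\chi(y)$ and $y^{(q-1)/n}$ determine each other. We proceed in three steps.

**Step 1.** *An efficient circuit outputs $f$ with probability at least $1/(2\cdot(2d)!)$.*

Let $R[x]=q^{-1/2}\chi(f(x))$ if $f(x)\ne0$, and $R[x]=q^{-1/2}$ otherwise. One copy of $R$ is prepared from the uniform superposition by a query, a phase computed by a discrete logarithm, and a second query that erases the answer.

Let $\Theta$ be the label of Proposition IV-A.1. Since $f$ has at most $d$ roots, $|\langle R,W_\Theta\rangle|\ge1-d/q$. Run Steps 1 and 2 of the algorithm with $k=d$ and $m=2d$. By Lemma V.1, they output $M=f$ with probability at least

$$\frac{(1-d/q)^{4d}}{(2d)!}\ge\frac{1-4d^2/q}{(2d)!}\ge\frac{3}{4\cdot(2d)!}.$$

Implement these steps, with the measurement deferred, by a unitary circuit whose output distribution is within $1/(4\cdot(2d)!)$ of the exact one. Its size is polynomial in $d$ and $\log q$.

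**Step 2.** *The correct output can be recognized.*

We use Weil's bound [25, Theorem 5.41]. If a monic polynomial $B$ is not an $n$-th power and has $j$ distinct roots in the algebraic closure, then

$$\Big|\sum_x\chi(B(x))\Big|\le(j-1)\sqrt q .$$

Let $\tilde f\ne f$ be monic and squarefree of degree $d$. Some root of $f$ is not a root of $\tilde f$, so $B=f\tilde f^{\,n-1}$ is not an $n$-th power.

Let $N$ be the number of $x$ with $\chi(f(x))=\chi(\tilde f(x))$. At least $N-d$ terms of the sum equal $1$, at most $d$ further points of agreement contribute $0$, and the other $q-N$ terms have real part at least $-1$. Therefore

$$2N-q-d\le(2d-1)\sqrt q .$$

Since $q\ge16d^2$, this gives $N\le(q+2d\sqrt q)/2\le3q/4$.

Query the oracle classically at $\lceil4(d\ln q+\ln100)\rceil$ independent random points. Call an output *good* if it is a monic squarefree polynomial of degree $d$ that agrees with all the answers. The polynomial $f$ is good. Any other candidate is good with probability at most $q^{-d}/100$. So, with probability at least $0.99$, the only good output is $f$.

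**Step 3.** *Amplification.*

Apply amplitude amplification to the circuit of Step 1, with the test of Step 2. It finds a good output after an expected number $O(\sqrt{(2d)!})$ of calls. Stop after a sufficiently large constant multiple of this bound. By Markov's inequality, we obtain $f$ with probability at least $2/3$.

The total number of operations is

$$\sqrt{(2d)!}\ (d\log q)^{O(1)}=O\big((2d)^d(\log q)^{O(1)}\big),$$

by Stirling's formula. This proves Theorem I-F.1. ∎

### F. Proof of Theorem I-F.2

Put $\kappa=\varepsilon^{4d}/(2d)!$. Call a label *heavy* if $|\langle R,W_\Theta\rangle|\ge\varepsilon$.

Fix $k$. Since $m\le2d$, Theorem III-C.1 gives $|\langle\Lambda R^{\otimes m},\Phi_\Theta\rangle|^2\ge\kappa$ for every heavy label with $\deg M=k$. These flags are orthonormal, and $\|\Lambda R^{\otimes m}\|\le1$. By Bessel's inequality, there are at most $1/\kappa$ of them. So there are at most $(d+1)/\kappa$ heavy labels in all.

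Implement each run of the algorithm with error at most $\kappa/2$. By Lemma V.1, a run with the right value of $k$ outputs a given heavy label with probability at least $\kappa/2$. For each $k\in\{0,\dots,d\}$, make

$$K=\Big\lceil\frac2\kappa\,\ln\frac{d+1}{\kappa\delta}\Big\rceil$$

independent runs, and list all the outputs. A given heavy label is missed with probability at most

$$\exp(-K\kappa/2)\le\frac{\kappa\delta}{d+1}.$$

By the union bound, the list contains every heavy label with probability at least $1-\delta$.

There are $(d+1)K$ runs. Each uses at most $2d$ copies of $R$, and a number of operations polynomial in $d$, $\log q$ and $\log(1/\kappa)$. Since $1/\kappa\le(2d/\varepsilon)^{4d}$, the stated bounds follow. ∎
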